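\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\Homeo}{Homeo}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\title[A Borel conjecture for foliated spaces]{Return equivalence, long tubes, and a Borel conjecture for foliated spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clark, Hurder and Lukina asked when the return dynamics of a foliated space determine it up to homeomorphism. For tiling spaces, Clark and Sadun gave a positive answer assuming unique ergodicity and a supply of small cocycles. We prove a foliated Borel conjecture that needs neither assumption, and does not need flat leaves. If a compact foliated space has finite tube dimension, and its leaves are contractible and uniformly quasi-isometric to a connected Lie group, then every leafwise homotopy equivalence to it is leafwise homotopic to a homeomorphism. This holds in every dimension. It applies to all free actions of simply connected nilpotent Lie groups on finite-dimensional compact metric spaces, and to all free Cantor bundles over smooth aspherical manifolds with polycyclic fundamental group. For minimal matchbox manifolds in this class, return equivalence is a complete topological invariant, and the path components of the homeomorphism group are weakly contractible.
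\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about recovering a foliated space from its transverse dynamics. The basic examples are matchbox manifolds, which are foliated spaces with totally disconnected transversals. They include solenoids, suspensions of group actions on Cantor sets, and tiling spaces with finite local complexity (FLC). A homeomorphism of minimal matchbox manifolds conjugates the return dynamics on suitable transversals, and one says that the two spaces are return equivalent. Clark, Hurder and Lukina \cite{CHL} asked when the converse holds. When the leaves are contractible, this is an analogue of the Borel conjecture that a closed aspherical manifold is determined by its fundamental group.

The converse is known in dimension one \cite{PS,AO}. Lightwood and Ormes \cite{LiO} proved it for suspensions of free minimal $\Z^2$ actions, in the language of bounded orbit injections. For solenoids with a simply connected leaf, it is reduced in \cite{CHL} to the classical Borel conjecture for finite covers of the base. In higher dimensions, Clark and Sadun \cite{CS} proved it for uniquely ergodic FLC tiling spaces on which the Ruelle--Sullivan map has dense image. They also showed that this density can fail, and they expected much weaker hypotheses to suffice. The averaging method of Julien and Sadun \cite{JS} does not need small cocycles, but it depends on flat leaves and on unique ergodicity, which make maps nearly linear at large scales.

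We prove a rigidity theorem that makes no use of linearity or of invariant measures. Its dynamical hypothesis is a variant of the tube dimension of \cite{EFR} and the dynamic asymptotic dimension of \cite{GWY}. For a subset $P$ of a foliated space, let $P^r$ be the set of points at leafwise distance at most $r$ from a point of $P$.

\begin{dfn}\label{tubedim}
A compact foliated space $\Om$ of finite covering dimension has {\bf finite tube dimension} if there is an integer $J$ with the following property. Let $r>0$, and let $\cW$ be a family of open sets such that every compact subset of every leaf lies in a member of $\cW$. Then $\Om$ is a finite union of compact sets $P$, colored with $J$ colors, such that each $P^r$ lies in a member of $\cW$ and the sets $P^r$ of any one color are disjoint.
\end{dfn}

\begin{thm}[Theorem \ref{relative}]\label{main}
Let $\Om$ be a compact foliated space of finite tube dimension whose leaves are contractible and uniformly quasi-isometric to a connected Lie group. Then every leafwise homotopy equivalence from a compact foliated space $M$ to $\Om$ is leafwise homotopic to a homeomorphism.
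\end{thm}

The leaves of $M$ need only be topological manifolds, and the transversals need not be totally disconnected. Leaves of dimension four are allowed, although counterexamples to the classical conjecture have been announced in that dimension \cite{OAI}. In the cases of most interest the hypotheses hold automatically.

\begin{thm}\label{cases}
The following spaces satisfy the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item Every finite-dimensional compact metrizable space with a free action of $\R^d$, or of any simply connected nilpotent Lie group.
\item Every Cantor bundle $\widetilde N\times_\Gamma X$, where $N$ is a closed smooth aspherical manifold and $\Gamma=\pi_1(N)$ is virtually polycyclic and acts freely on the Cantor set $X$.
\item The same bundles when $\Gamma$ is instead a cocompact lattice in a connected Lie group, provided that the free action on $X$ has finite dynamic asymptotic dimension.
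\end{enumerate}
\end{thm}

Case (1) contains all aperiodic FLC tiling spaces, all finite-dimensional aperiodic tiling spaces of infinite local complexity, and foliations of closed manifolds such as those by the orbits of free horospherical flows. Case (2) includes leaves of exponential growth. For all the minimal matchbox manifolds among these spaces, we answer the question of Clark, Hurder and Lukina.

\begin{thm}\label{return}
Let $\Om$ be a minimal matchbox manifold satisfying the hypotheses of Theorem \ref{main}, and let $M$ be any minimal matchbox manifold with contractible leaves. The following are equivalent:
\begin{enumerate}
\item $M$ and $\Om$ are return equivalent.
\item $M$ and $\Om$ are homotopy equivalent.
\item $M$ and $\Om$ are homeomorphic.
\end{enumerate}
\end{thm}

In particular, two aperiodic minimal FLC tiling spaces of any dimension are homeomorphic exactly when they are return equivalent. Continuous orbit equivalences are return equivalences, and so are bounded orbit injections in the sense of \cite{LaO}. Thus free minimal $\Z^d$ actions related in either way have homeomorphic suspensions.

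A relative form of Theorem \ref{main} also determines the weak homotopy type of the homeomorphism group.

\begin{thm}\label{homeo}
Let $\Om$ be a matchbox manifold satisfying the hypotheses of Theorem \ref{main}. Then homotopic homeomorphisms of $\Om$ are isotopic, the group $\pi_0\Homeo(\Om)$ is the group of homotopy classes of self-equivalences, and each path component of $\Homeo(\Om)$ is weakly contractible.
\end{thm}

In this respect an aperiodic tiling space is more rigid than a torus, since tori of large dimension have homotopic homeomorphisms that are not isotopic \cite{Hat}. For earlier work on mapping class groups of tiling spaces and solenoids, see \cite{Kw,HL}.

The proof builds a homeomorphism on long tubes, one color at a time. The difficulty is to patch two homeomorphisms whose distance apart is bounded but not small. The geometric core of the paper, Proposition \ref{slabs}, does this on solvable Lie groups, relative to an arbitrary closed set and continuously in a parameter. Its absolute, parameter-free case is a bounded Borel theorem, which in dimensions at least five is a case of the work of Guentner, Tessera and Yu \cite{GTY}. We use instead the theorems of Chapman--Ferry and Edwards--Kirby. Patching local approximations by local contractibility is an idea used by Tukia and V\"ais\"al\"a \cite{TV}. Our induction over slabs is modeled on the Hurewicz theorem for asymptotic dimension \cite{BD}.

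Section \ref{sec-fol} collects facts about foliated spaces. Section \ref{sec-euclid} treats small errors in Euclidean space, and section \ref{sec-solv} treats bounded errors in solvable groups. We prove Theorem \ref{main} in section \ref{sec-rigid} and Theorem \ref{cases} in section \ref{sec-covers}. Section \ref{sec-return} contains the proofs of Theorems \ref{return} and \ref{homeo}.

\section{Foliated spaces and tubes}\label{sec-fol}

A {\bf foliated space} is a compact metrizable space covered by charts $T\times\R^d$, with $d\ge1$, whose transition maps locally preserve the plaques $\{t\}\times\R^d$. Leaves always carry their manifold topology. The target space $\Om$ is assumed to be leafwise smooth, as in \cite[Chapter 11]{CC}, and we fix a leafwise Riemannian metric on it. We write $\dist$ for the leafwise distance, which is infinite between different leaves. No smoothness is assumed of $M$.

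A map is {\bf foliated} if it is continuous and sends leaves into leaves. A homotopy of foliated maps is {\bf leafwise} if the track of each point stays in one leaf. A {\bf leafwise homotopy equivalence} is a foliated map with a foliated inverse up to leafwise homotopy. In a matchbox manifold the leaves are the path components, so every homotopy equivalence between matchbox manifolds is leafwise.

A leaf meets a chart in countably many plaques. Hence a connected subset of a chart that lies in one leaf lies in one plaque, and foliated maps are continuous on leaves. Fix a finite atlas whose plaques are relatively compact in their leaves. By compactness, the tracks of a leafwise homotopy are each covered by a bounded number of plaques.

Suppose from now on that the leaves are simply connected. A {\bf tube} is an open embedding $\alpha$ of a product $\Sigma\times N$, where $\Sigma$ is locally compact and $N$ is a $d$-manifold, such that each $\alpha_s=\alpha(s,\cdot)$ maps $N$ into a leaf. Every relatively compact open subset of a leaf is a plaque $\alpha_o(N)$ of some tube. This is Reeb stability \cite[\S11.4]{CC}. In the topological case, the product structures of the charts are merged using Siebenmann's Union Lemma \cite[\S6]{Si}.

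The holonomy groupoid $\cG$ is the set of pairs of points in a common leaf, with charts $(s,p,q)\mapsto(\alpha_s(p),\alpha_s(q))$ given by tubes. It is locally compact and second countable. Its first projection is a submersion, that is, it looks locally like the projection of a product, and its fibers are the leaves. On the groupoid of $\Om$, the function $\dist$ is continuous and proper. We use three consequences.
\begin{itemize}
\item If $P\subset\Om$ is compact, then so is $P^r$.
\item Two continuous maps into $\Om$ at bounded leafwise distance define a continuous map into $\cG$. Indeed, the compact set $\{\dist\le C\}$ embeds in $\Om\times\Om$.
\item If the leaves of $\Om$ are contractible, they are {\bf uniformly contractible}: for each $r$ there is an $R$ such that every $r$-ball contracts inside the concentric $R$-ball. A tube carries the contraction of one ball to all nearby balls, and $\Om$ is compact.
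\end{itemize}

\begin{lem}\label{lift}
Let $E\to B$ be a surjective submersion of locally compact, second countable Hausdorff spaces whose fibers are contractible manifolds. Every map to $B$ from a finite-dimensional compact metrizable space lifts to $E$, and the lift can be prescribed on any closed subset.
\end{lem}

\begin{proof}
The space $E$ is completely metrizable. The fibers are closed and contractible, and the submersion charts show that they are equi-locally contractible and vary lower semicontinuously. These are the hypotheses of Michael's finite-dimensional selection theorem \cite[Theorem 1.2]{Mi}.
\end{proof}

A {\bf proper equivalence} is a proper map $F:L\to Y$ of manifolds without boundary, together with a proper map $G:Y\to L$ and proper homotopies $FG\simeq\id$ and $GF\simeq\id$. Its {\bf tracks} are the tracks of the first homotopy and the images under $F$ of the tracks of the second. All of them lie in $Y$. If they all have diameter at most $C$, we call $F$ a {\bf $C$-equivalence}. Compactly supported cohomology shows that $\dim L=\dim Y$.

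\begin{lem}\label{basic}
Let $\Om$ have contractible leaves, and let $f:M\to\Om$ be a leafwise homotopy equivalence. Then $f$ induces a bijection between the sets of leaves and local homeomorphisms between transversals. There is a constant $c$ such that $f$ restricts to a $c$-equivalence on every leaf.
\end{lem}

\begin{proof}
Let $g$ be an inverse. Both $gf$ and $fg$ preserve each leaf, which gives the bijection. The germs that $gf$ and $fg$ induce on transversals are the holonomy germs along the tracks of the homotopies, so they are invertible. A germ induced by $g$ at $f(m)$ therefore has inverses on both sides. It follows that the germ induced by $f$ at $m$ is invertible.

The tracks are covered by boundedly many plaques, which gives $c$. If $A$ is compact in a leaf of $\Om$, then $f^{-1}(A)$ lies within boundedly many plaques of the compact set $g(A)$. Hence $f$ is proper on leaves. Since the tracks are bounded, $g$ and the homotopies are also proper on leaves.
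\end{proof}

In particular $M$ has contractible leaves, and it is finite-dimensional if $\Om$ is.

\section{Small errors in Euclidean space}\label{sec-euclid}

We use the sup norm on $\R^k$ and write $B_r=[-r,r]^k$. We need the following three theorems, each valid in every dimension $d$.

\smallskip
\noindent{\bf (EK)} (Edwards--Kirby \cite[Theorem 5.1]{EK}.) Let $U\subset\R^d$ be open and $A\subset U$ compact. Let $D_j$ be finitely many closed sets with neighborhoods $V_j$. For embeddings $e:U\to\R^d$ close enough to the inclusion, there is a deformation through embeddings $e_t$, $0\le t\le1$, continuous in $(e,t)$, with the following properties. We have $e_0=e$, and $e_1=\id$ on $A$. Outside a fixed compact subset of $U$, $e_t=e$. If $e$ is the inclusion, so is every $e_t$. If $e=\id$ on $V_j\cap U$, then every $e_t=\id$ on $D_j\cap U$.

\smallskip
\noindent{\bf (CF)} For every $\eps>0$ there is a $\delta>0$ such that every $\delta$-equivalence from a closed $d$-manifold to the round sphere $\mathbb S^d$ is $\eps$-close to a homeomorphism. This is due to Chapman and Ferry \cite{CF} for $d\ge5$, to Ferry and Weinberger \cite{FW} for $d=4$, and to Jakobsche \cite{J2,J3} for $d=2,3$, using the Poincar\'e conjecture when $d=3$. It is elementary for $d=1$.

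\smallskip
\noindent{\bf (R)} A manifold without boundary that is properly homotopy equivalent to $\R^d$ is homeomorphic to $\R^d$. This is classical for $d\le2$. For $d\ge3$ it is the characterization of $\R^d$ as the contractible open manifold that is simply connected at infinity; see \cite{Gu} for the statement and its sources.

\smallskip
Below, $\Sigma$ is a metrizable parameter space. For $K\subset\Sigma\times\R^d$ we write $K_s$ for the slice over $s$. The sum $K+B_r$ is taken in each slice, and it is closed if $K$ is.

\begin{lem}\label{extend}
For every $R$ there is a $\delta>0$ with the following property. Let $K\subset\Sigma\times B_R$ be closed, and let $O$ be an open set containing $K+B_5$. Let $e:O\to\R^d$ be continuous, with each $e_s$ injective and $\delta$-close to the identity. Then there is a continuous family of homeomorphisms $k_s$ of $\R^d$, each within $1$ of the identity, such that $k_s=e_s$ on $K_s$.
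\end{lem}

\begin{proof}
Put $K'=K+B_1$. List the integer points of $B_{R+2}$ as $z_1,\dots,z_q$, and fix radii $2>r_1>\dots>r_q>1/2$. Call $i$ {\bf active} at $s$ if $K'_s$ meets $z_i+B_{1/2}$. The set of such $s$ is closed, and it lies in the open set where $z_i+B_3\subset O_s$. Choose a continuous $t_i:\Sigma\to[0,1]$ that is supported in this open set and equals $1$ wherever $i$ is active.

Starting from $e^0=e$, we define $e^i_s$ by deforming $e^{i-1}_s$ for time $t_i(s)$. We use (EK) with
$$U=z_i+\intr B_3,\quad A=z_i+B_{r_i},\quad D_j=z_j+B_{r_i},\quad V_j=z_j+B_{r_{i-1}}\quad(j<i).$$
The deformation changes the embedding only in a compact subset of $U$, so it does not change the image of $U$. Thus $e^i_s=e^{i-1}_s\kappa^i_s$, where $\kappa_s^i$ is a homeomorphism of $\R^d$ supported in $O_s$ and depending continuously on $s$. There are only $q$ steps. If $\delta$ is small enough, every step is therefore defined, and $\kappa_s=\kappa^1_s\cdots\kappa^q_s$ is within $1$ of the identity.

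By induction, $e^i_s=\id$ on $z_j+B_{r_i}$ for every $j\le i$ that is active at $s$. Hence $e_s\kappa_s=\id$ on $K'_s$. If $v\in K_s$, then $e_s(v)\in K'_s$, and injectivity of $e_s$ gives $\kappa_s(e_s(v))=v$. Take $k_s=\kappa_s^{-1}$.
\end{proof}

We next set up the patching problem. Let $F:L\to Y$ be a proper equivalence, and let $K\subset\Sigma\times Y$ be closed. Put $\widetilde K=\{(s,m):(s,F(m))\in K\}$.

\begin{dfn}
A {\bf solution near $K$} is a continuous map $(s,m)\mapsto h_s(m)\in Y$, defined on an open neighborhood of $\widetilde K$ in $\Sigma\times L$, such that each $h_s$ is locally injective. It is a {\bf $\delta$-solution} if $h_s(m)$ is always $\delta$-close to $F(m)$. Two solutions {\bf agree near $K$} if they coincide on a neighborhood of $\widetilde K$.
\end{dfn}

Each $h_s$ is a local homeomorphism, by invariance of domain. Solutions are treated as germs along closed sets. So if we have solutions near the members of a locally finite closed family, and they agree near the intersections, then after shrinking their domains they combine into a solution near the union.

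\begin{prop}\label{euclid}
For all $\rho,\eps>0$ there is a $\delta\in(0,\eps)$ with the following property. Let $F:L\to\R^d$ be a proper equivalence whose tracks meeting $B_{\rho+\eps}$ have diameter at most $\delta$. Let $K\subset\Sigma\times B_\rho$ be closed, and let $h$ be a $\delta$-solution near $K+B_\eps$. Then there is an $\eps$-solution near $\Sigma\times B_\rho$ that agrees with $h$ near $K$.
\end{prop}

\begin{proof}
Rescale so that $\eps=20$, and fix a small $\eta>0$. Let $c_0:\R^d\to\mathbb S^d$ map $\intr B_{\rho+19}$ homeomorphically onto $\mathbb S^d\setminus\{\infty\}$ and send everything else to $\infty$. This map is uniformly continuous. It is a uniform limit of homeomorphisms $c:\R^d\to\mathbb S^d\setminus\{\infty\}$ that agree with it on $B_{\rho+18}$.

If $\delta$ is small and $c$ is close to $c_0$, then $c$ takes every track of $F$ to a small set. By (R), the one-point compactification $L^+$ is a sphere. By (CF), the extension $L^+\to\mathbb S^d$ of $cF$ is close to a homeomorphism $H$. Then $\chi=H^{-1}c$ is an open embedding of $\intr B_{\rho+17}$ in $L$. For $\delta$ small enough, $F\chi$ is $\eta$-close to the identity, and the image of $\chi$ contains $F^{-1}(B_{\rho+16})$.

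The maps $e_s=h_s\chi$ are defined on an open set $O_0\supset K+B_{11}$. They are local homeomorphisms within $\delta+\eta$ of the identity. Let $O$ be the open set of points $(s,v)$ with $\{s\}\times(v+B_1)\subset O_0$. We claim that $e_s$ is injective on $O_s$. Any point with the same image as $v$ lies in the cube $v+B_1$. On this cube $e_s$ has degree one over $e_s(v)$, by the straight-line homotopy. Since the cube is connected, all local degrees have the same sign, so $v$ is the only preimage.

Choose a closed neighborhood $K_1\subset\Sigma\times B_{\rho+2}$ of $K+B_1$ with $K_1+B_5\subset O$. If $\delta+\eta$ is small enough, Lemma \ref{extend} gives homeomorphisms $k_s$ that agree with $e_s$ on $K_1$. The maps $k_s\chi^{-1}$ form a $2$-solution near $\Sigma\times B_\rho$, and they agree with $h$ near $K$.
\end{proof}

\section{Bounded errors in solvable groups}\label{sec-solv}

In $\R^d$, a bounded error becomes small after rescaling. A solvable group cannot in general be rescaled, but we can rescale one coordinate at a time. To do so, we keep track of bounded errors in some directions and small errors in the others.

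Let $S$ be a simply connected solvable Lie group with a left-invariant Riemannian metric. Points $(g,v)$ and $(g',v')$ of $S\times\R^k$ are {\bf $(C,\delta)$-close} if $\dist(g,g')\le C$ and $|v-v'|\le\delta$. This defines $(C,\delta)$-solutions, and the closed slicewise neighborhood $K^{(C,\delta)}$ of a closed set $K$. A proper equivalence to $S\times\R^k$ is {\bf $(C,\delta)$-controlled over} a set if any two points of a track meeting that set are $(C,\delta)$-close.

\begin{prop}\label{slabs}
Given $S$, $k\ge0$, $\rho\ge1$ and $0<\eps\le1$, there is a $\delta\in(0,\eps)$ such that for every $C$ there is a $C'\ge C$ with the following property. Let $F:L\to S\times\R^k$ be a proper equivalence that is $(C,\delta)$-controlled over $S\times B_{\rho+\eps}$. Let $K\subset\Sigma\times S\times B_\rho$ be closed, and let $h$ be a $(C,\delta)$-solution near $K^{(C',\eps)}$. Then there is a $(C',\eps)$-solution near $\Sigma\times S\times B_\rho$ that agrees with $h$ near $K$.
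\end{prop}

It is essential that $\delta$ does not depend on $C$.

\begin{proof}
We use induction on $\dim S$, for all $k,\rho,\eps$ at once. When $S$ is trivial, the statement is Proposition \ref{euclid}. Otherwise there is a surjective homomorphism $\tau:S\to\R$ whose kernel $S'$ is again simply connected and solvable. Fix a one-parameter subgroup $a(t)$ with $\tau(a(t))=t$.

\smallskip
{\bf Step 1: The small constants.} We use two instances of the statement for $S'\times\R^{k+1}$. The {\em odd instance} has radius $\rho$ and tolerance $\eps/2$; call its constant $\delta_2$. The {\em even instance} has radius $\rho+\eps/2$ and tolerance $\delta_2$; its constant is our $\delta$. Thus $\delta<\delta_2<\eps/2$.

\smallskip
{\bf Step 2: The slabs.} Given $C$, choose $T$ so that $\dist(g,g')\le C$ implies $|\tau(g)-\tau(g')|\le\delta T$. Call $(g,v)$ and $(g',v')$ {\bf $[D,\eta]$-close} if they are $(D,\eta)$-close and also $|\tau(g)-\tau(g')|\le\eta T$. By the choice of $T$, points that are $(C,\delta)$-close are $[C,\delta]$-close.

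For $n\in\Z$, define a homeomorphism $\Phi_n:S'\times\R^{k+1}\to S\times\R^k$ by
$$\Phi_n(y,t,v)=\bigl(a(2n\rho T)\,y\,a(tT),\ v\bigr).$$
If $g$ and $g'$ are the first coordinates of $\Phi_n(y,t,v)$ and $\Phi_n(y',t',v')$, then
$$g^{-1}g'=a(-tT)\,y^{-1}y'\,a(t'T),\qquad \tau(g')-\tau(g)=(t'-t)T.$$
The subgroup $S'$ is closed. So there is an increasing function $\lambda$ with $\lambda(D)\ge D$, depending on $T$ but not on $n$, such that for points with $|t|,|t'|\le\rho+3$:
\begin{equation}\label{convert}
\begin{aligned}
(D,\eta)\text{-close in the chart }\Phi_n&\ \Longrightarrow\ [\lambda(D),\eta]\text{-close},\\
[D,\eta]\text{-close}&\ \Longrightarrow\ (\lambda(D),\eta)\text{-close in the chart }\Phi_n.
\end{aligned}
\end{equation}
All the points that we compare below satisfy this bound on $t$. Put
$$A_n=\Sigma\times\Phi_n(S'\times B_\rho),\qquad A_n^+=\Sigma\times\Phi_n(S'\times B_{\rho+\eps/2}).$$
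The $A_n$ cover $\Sigma\times S\times B_\rho$. The $A_n^+$ are disjoint for $n$ of a given parity.

\smallskip
{\bf Step 3: The large constants.} Let $C_1^*$ be the constant that the even instance assigns to $\lambda(C)$, and put $C_1=\lambda(C_1^*)$. Let $C_2^*$ be the constant that the odd instance assigns to $\lambda(C_1)$, and put $C_2=\lambda(C_2^*)$. We take $C'=C_1+C_2$.

Now let $F$, $K$ and $h$ be given. By (\ref{convert}), each $\Phi_n^{-1}F$ is $(\lambda(C),\delta)$-controlled over $S'\times B_{\rho+\eps}$. This is enough control for both instances.

\smallskip
{\bf Step 4: Even slabs.} Let $K_1=K^{[C_2,\eps/2]}$, and let $n$ be even. The $(C_1^*,\delta_2)$-neighborhood of $K_1\cap A_n^+$, taken in the chart $\Phi_n$, lies in
$$K_1^{[C_1,\delta_2]}\subset K^{(C',\eps)}.$$
Near that neighborhood, $h$ is a $(\lambda(C),\delta)$-solution in the chart. The even instance and (\ref{convert}) give a $[C_1,\delta_2]$-solution near $A_n^+$ that agrees with $h$ near $K_1\cap A_n^+$. These solutions combine with $h$ into a $[C_1,\delta_2]$-solution $h'$ near
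$$K_1\cup\bigcup_{n\text{ even}}A_n^+.$$

\smallskip
{\bf Step 5: Odd slabs.} Let $K_2=K\cup\bigcup_{n\text{ even}}A_n$. Then $h'$ is defined near $K_2^{[C_2,\eps/2]}$. For odd $n$, this set contains the $(C_2^*,\eps/2)$-neighborhood of $K_2\cap A_n$ in the chart $\Phi_n$. Near that neighborhood, $h'$ is a $(\lambda(C_1),\delta_2)$-solution in the chart. The odd instance gives a $[C_2,\eps/2]$-solution near $A_n$ that agrees with $h'$ near $K_2\cap A_n$. These solutions combine with the germ of $h'$ near $K_2$ into a $(C',\eps)$-solution near $\Sigma\times S\times B_\rho$. It agrees with $h$ near $K$.
\end{proof}

The case $k=0$ is the one that we need.

\begin{cor}\label{bounded}
For every $C$ there is a $C'\ge C$ with the following property. Let $F:L\to S$ be a $C$-equivalence, let $K\subset\Sigma\times S$ be closed, and let $h$ be a $C$-solution near $K^{C'}$. Then there is a $C'$-solution defined on all of $\Sigma\times L$ that agrees with $h$ near $K$. In particular, $F$ is $C'$-close to a homeomorphism.
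\end{cor}

\begin{proof}
For the last sentence, take $K$ empty and $\Sigma$ a point. The solution is a local homeomorphism at bounded distance from a proper map. It is therefore proper, and hence a covering of the simply connected space $S$ by the connected space $L$.
\end{proof}

\begin{cor}\label{straighten}
Suppose that the leaves of $\Om$ are contractible and uniformly quasi-isometric to a connected Lie group. Then there are a simply connected solvable Lie group $S$ and, for each leaf $\ell$, a homeomorphism $u_\ell:\ell\to S$, such that the $u_\ell$ are quasi-isometries with uniform constants.
\end{cor}

\begin{proof}
Every connected Lie group is quasi-isometric to a simply connected solvable one \cite[Lemma 6.7]{Co}, which we take as $S$. Both $S$ and the leaves are uniformly contractible. Triangulate them with simplices of diameter at most $1$. By induction over skeleta, a quasi-isometry $\ell\to S$ and its coarse inverse can be replaced by continuous maps at bounded distance from them. In the same way, the two composites are joined to the identity maps by homotopies with bounded tracks. The bounds depend only on the quasi-isometry constants, the dimensions and the contractibility functions. Now apply Corollary \ref{bounded}.
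\end{proof}

\section{The rigidity theorem}\label{sec-rigid}

In this section $\Om$ satisfies the hypotheses of Theorem \ref{main}, and $f:M\to\Om$ is a leafwise homotopy equivalence. Take $S$ and $u_\ell$ from Corollary \ref{straighten}. For a leaf $\ell$, put $L=f^{-1}(\ell)$ and $F=u_\ell f:L\to S$. By Lemma \ref{basic}, all these maps $F$ are $c$-equivalences for a single constant $c$.

\begin{lem}\label{charts}
Let $\ell$ be a leaf and $Q\subset S$ a closed ball. There are open sets $N\supset Q$ in $S$ and $D\supset F^{-1}(Q)$ in $L$, and tubes $\alpha:\Sigma\times N\to\Om$ and $\chi:\Sigma\times D\to M$, with the following properties.
\begin{enumerate}
\item $\alpha_o=u_\ell^{-1}$ for some $o\in\Sigma$. For all $s,p,q$, the numbers $\dist(\alpha_sp,\alpha_sq)$ and $\dist(\alpha_op,\alpha_oq)$ differ by at most $1$.
\item $f\chi(s,m)=\alpha(s,F_s(m))$, where $\dist(F_s(m),F(m))\le1$.
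\item $f^{-1}(\alpha(\Sigma\times Q))\subset\chi(\Sigma\times D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $D$ connected and relatively compact, and choose $N$ relatively compact and containing $Q\cup F(\overline D)$. Take tubes around slightly larger sets than $D$ and $u_\ell^{-1}(N)$. The map $f$ sends each plaque of the first tube near $D$ into a single plaque of the second. By Lemma \ref{basic}, the induced map of parameter spaces is a local homeomorphism, and we use it to identify them. Properties (1) and (2) hold by continuity after shrinking $\Sigma$.

The open set $\chi(\Sigma\times D)$ contains $f^{-1}(\alpha(\{o\}\times Q))$. Since $M$ is compact, it contains $f^{-1}(\alpha(\Sigma_1\times Q))$ for some open neighborhood $\Sigma_1$ of $o$. By (2), replacing $\Sigma$ with $\Sigma_1$ gives (3).
\end{proof}

By (1), there is one increasing function $\omega$, with $\omega(t)\ge t$, such that every $\alpha_s$ and every $\alpha_s^{-1}$ takes distances at most $t$ to distances at most $\omega(t)$. It does not depend on $\ell$ or $Q$. A path that leaves $\alpha_s(Q)$ must cross $\alpha_s(\partial Q)$. Hence
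\begin{equation}\label{inside}
p\in Q,\quad \dist(p,\partial Q)>\omega(t)\quad\Longrightarrow\quad\{\alpha(s,p)\}^t\subset\alpha(\{s\}\times Q).
\end{equation}

Theorem \ref{main} is the case $A=\emptyset$ of the following.

\begin{thm}\label{relative}
Let $A\subset\Om$ be a closed union of leaves, and suppose that $f$ is locally injective on leaves over a neighborhood of $A$. Then $f$ is leafwise homotopic to a homeomorphism that agrees with $f$ on $f^{-1}(A)$.
\end{thm}

\begin{proof}
For a compact set $Z\subset\Om$, a {\bf $C$-solution near $Z$} now means a continuous map $h$ from a neighborhood of $f^{-1}(Z)$ to $\Om$ that is locally injective on leaves and satisfies $\dist(h(m),f(m))\le C$. We fix all constants first, then choose a cover, and then extend a solution over one color at a time.

\smallskip
{\bf Step 1: Constants.} Let $J$ be as in Definition \ref{tubedim}, and put $C_0=0$. For $0\le j<J$, let $R_j$ be the constant that Corollary \ref{bounded} assigns to $\max(c,\omega(C_j)+1)$, and put
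$$C_{j+1}=\omega(R_j+2),\qquad r_j=C_{j+1}+\dots+C_J,\qquad r_J=0.$$
The $C_j$ are increasing.

\smallskip
{\bf Step 2: The cover.} For each leaf $\ell$ and each open ball $Q_0\subset S$, let $Q$ be the concentric closed ball whose radius is larger by $2\omega(C_J)+2$. Apply Lemma \ref{charts} to $\ell$ and $Q$. The resulting open sets $\alpha(\Sigma\times Q_0)$ form a family $\cW$ as in Definition \ref{tubedim}. Take a colored cover for this family and for $r=r_0$. Let $A_j$ be the union of $A$ and the pieces of colors $1,\dots,j$.

We show by induction that there is a $C_j$-solution near $A_j^{r_j}$ that equals $f$ over $A$. For $j=0$ we have $A_0^{r_0}=A$, and $f$ itself will do.

\smallskip
{\bf Step 3: Adding a color.} Let $h$ be a $C_j$-solution near $A_j^{r_j}$, and let $P$ be a piece of color $j+1$. Choose tubes $\alpha,\chi$ from Step 2 with $P^{r_0}\subset\alpha(\Sigma\times Q_0)$. Put
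$$Z=A_j^{r_{j+1}}\cap P^{r_{j+1}},$$
and let $K\subset\Sigma\times S$ be the closed slicewise $1$-neighborhood of the compact set $\alpha^{-1}(Z)$.

Suppose that $(s,F(m))\in K^{R_j}$. Then $F(m)\in Q$, so $m\in D$. By Lemma \ref{charts}(2), $F_s(m)$ is within $R_j+2$ of the slice of $\alpha^{-1}(Z)$ over $s$. Hence $f\chi(s,m)$ lies in $Z^{C_{j+1}}\subset A_j^{r_j}$, and $h$ is defined near $\chi(s,m)$. By (\ref{inside}) and the choice of $Q$, the values of $h$ there lie in the corresponding plaques of $\alpha$. Therefore
$$\tilde h_s=\alpha_s^{-1}\,h\,\chi_s$$
is an $(\omega(C_j)+1)$-solution for $F$ near $K^{R_j}$, in the sense of section \ref{sec-euclid}.

Corollary \ref{bounded} gives an $R_j$-solution $\tilde h'$ on $\Sigma\times L$ that agrees with $\tilde h$ near $K$. By Lemma \ref{charts}(3), the formula
$$h_P(\chi(s,m))=\alpha(s,\tilde h'_s(m))$$
defines a map on $f^{-1}(\alpha(\Sigma\times Q_0))$. Here $\tilde h'_s(m)$ is within $R_j+1$ of $F_s(m)\in Q_0$, so it lies in $Q$. Thus $h_P$ is a $C_{j+1}$-solution near $P^{r_{j+1}}$. If $f\chi(s,m)\in Z$, then $(s,F(m))\in K$, so $h_P$ agrees with $h$ near $f^{-1}(Z)$.

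The sets $P^{r_{j+1}}$ of color $j+1$ are disjoint and compact. So the maps $h_P$ combine with the germ of $h$ near $A_j^{r_{j+1}}$ into a $C_{j+1}$-solution near $A_{j+1}^{r_{j+1}}$. This completes the induction.

\smallskip
{\bf Step 4: Conclusion.} Since $A_J=\Om$, we obtain a continuous map $h:M\to\Om$ within distance $C_J$ of $f$. On each leaf it is a proper local homeomorphism to a simply connected leaf, and hence a homeomorphism. Like $f$, it is bijective on the set of leaves. It is therefore a continuous bijection of compact Hausdorff spaces.

Finally, $(f,f)$ and $(f,h)$ are two continuous lifts of $f$ to $\cG$. Lemma \ref{lift}, applied to $M\times[0,1]$, joins them through lifts of $f$. The second coordinate is a leafwise homotopy from $f$ to $h$.
\end{proof}

\section{Covers by long tubes}\label{sec-covers}

We now verify Definition \ref{tubedim} in two settings. The first proof follows the pattern of the marker arguments in \cite{Sz,KR,EFR}.

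\begin{prop}\label{nil}
Let $\Om$ be a finite-dimensional compact foliated space whose leaves are simply connected and uniformly quasi-isometric to a connected nilpotent Lie group. Then $\Om$ has finite tube dimension.
\end{prop}

\begin{proof}
Let $n=\dim\Om$. Large balls in a nilpotent Lie group have volume comparable to a fixed power of the radius \cite{Gv}. So there is a $b$ such that, for all large $\rho$, a leafwise ball of radius $3\rho$ contains at most $b$ points with mutual distances greater than $\rho$. We show that $J=(n+1)b$ works.

Given $r$ and $\cW$, take such a $\rho>\max(2,2Jr)$. Using tubes, choose finitely many local transversals $\Sigma_i$ and compact sets $K_i\subset\Sigma_i$ with $\bigcup K_i^1=\Om$. Choose them so small that $\Sigma_i^{5\rho}$ lies in a member of $\cW$, and that distinct points of $\Sigma_i$ are at distance greater than $10\rho$.

\smallskip
{\bf Step 1: Splitting the leaves.} We find unions of leaves $Z_0,\dots,Z_n$ that cover $\Om$ and meet each $\Sigma_i$ in sets of dimension at most zero. Let $Y_n$ be the disjoint union of the $\Sigma_i$. The relation of lying in one leaf is a countable union of graphs of homeomorphisms between compact subsets of $Y_n$.

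Suppose that $Y_k\subset Y_n$ is saturated, $\sigma$-compact and of dimension at most $k$. Choose a countable base of $Y_k$ whose boundaries in $Y_k$ have dimension at most $k-1$. Let $Y_{k-1}$ be the saturation of the union of these boundaries. It is $\sigma$-compact, and by the countable sum theorem \cite[\S1.5]{En} it has dimension at most $k-1$. The difference $Y_k\setminus Y_{k-1}$ has dimension at most zero, and $Y_{-1}$ is empty. Let $Z_k$ be the union of the leaves through $Y_k\setminus Y_{k-1}$. By the separation theorem \cite[\S1.2]{En}, every point of $\Sigma_i$ has arbitrarily small neighborhoods in $\Sigma_i$ whose boundaries miss $Z_k$.

\smallskip
{\bf Step 2: Markers.} By induction on $i$, we construct relatively compact open sets $V_{i,k}\subset\Sigma_i$, for $0\le k\le n$, such that:
\begin{enumerate}
\item the boundary of $V_{i,k}$ misses $Z_k$;
\item $\overline{V_{i,k}}$ misses $(\overline{V_{j,k}})^\rho$ for $j<i$;
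\item each point of $K_i$ is at distance less than $\rho+1$ from some $V_{j,k}$ with $j\le i$.
\end{enumerate}
The points of $K_i$ for which (3) is not yet satisfied by the sets with $j<i$ form a compact set. Let $x$ be one of them, with $x\in Z_k$. By (1), a point of $\overline{V_{j,k}}$ on the leaf of $x$ lies in $V_{j,k}$. So $x$ is outside the compact set $\bigcup_{j<i}(\overline{V_{j,k}})^\rho$. Choose a relatively compact neighborhood of $x$ in $\Sigma_i$ whose closure misses that set and whose boundary misses $Z_k$. Take a finite subcover, and let $V_{i,k}$ be the union of its members associated with $k$.

\smallskip
{\bf Step 3: Colors.} Write $a$ for a pair $(i,k)$. Every point of $\Om$ is at distance less than $2\rho$ from some $V_a$. By compactness, there are compactly supported continuous functions $\theta_a:V_a\to[0,1]$ such that every point is within $2\rho$ of a point where some $\theta_a$ equals $1$. Put
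$$\varphi_a(x)=\sup_{v\in V_a}\theta_a(v)\max\bigl(0,\,3\rho-\dist(x,v)\bigr),$$
with $\varphi_a=0$ if $V_a$ is empty. These functions are continuous, and they are $1$-Lipschitz along leaves. At each point the largest of them is at least $\rho$. By (2), at most $J$ of them are nonzero there.

For a set $I$ of indices with $1\le|I|\le J$, let
$$P_I=\Bigl\{x:\ \min_{a\in I}\varphi_a(x)-\max_{a\notin I}\varphi_a(x)\ge\rho/J\Bigr\},$$
where an empty maximum is $0$. Listing the values at $x$ in decreasing order shows that these compact sets cover $\Om$. If $(i,k)\in I$, then $P_I^r\subset\Sigma_i^{5\rho}$.

Give $P_I$ the color $|I|$. If $I\ne I'$ have the same size, take $a\in I\setminus I'$ and $a'\in I'\setminus I$. The $2$-Lipschitz function $\varphi_a-\varphi_{a'}$ is at least $\rho/J$ on $P_I$ and at most $-\rho/J$ on $P_{I'}$. So these sets are at distance at least $\rho/J>2r$.
\end{proof}

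A free action of $\Gamma$ on a Cantor set $X$ has {\bf finite dynamic asymptotic dimension} \cite{GWY} if there is an $n$ with the following property. For every finite symmetric $E\subset\Gamma$, there is a clopen partition $X=U_0\sqcup\dots\sqcup U_n$ such that the equivalence relation on each $U_k$ generated by $x\sim\gamma x$, for $\gamma\in E$ and $x,\gamma x\in U_k$, involves only finitely many elements of $\Gamma$.

\begin{prop}\label{dad}
If $N$ is a closed smooth manifold and $\Gamma=\pi_1(N)$ acts freely on a Cantor set $X$ with finite dynamic asymptotic dimension, then $\Om=\widetilde N\times_\Gamma X$ has finite tube dimension.
\end{prop}

\begin{proof}
Lift a metric from $N$, regard $X$ as a fiber, and choose $t$ with $X^t=\Om$. Given $r$ and $\cW$, choose $E$ so that points of $X$ within distance $2(r+t)$ differ by an element of $E$. The resulting relation on $U_k$ is a finite union of graphs of group elements restricted to clopen sets. Its classes are finite, and its quotient is a compact zero-dimensional Hausdorff space.

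For each class $O$, the compact set $O^{r+t}$ lies in one leaf, and hence in a member of $\cW$. This member also contains $V^{r+t}$ for a small saturated clopen neighborhood $V$ of $O$. So $U_k$ can be partitioned into finitely many saturated clopen sets $V$ with this property. Take the sets $V^t$ as the pieces of color $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cases}]
A free action of a Lie group has local slices (see \cite{EFR}), so it defines a foliated space whose leaves are isometric to the group. Case (1) now follows from Proposition \ref{nil}.

In cases (2) and (3), each leaf is a copy of $\widetilde N$, which is contractible and quasi-isometric to $\Gamma$. A cocompact lattice is quasi-isometric to the ambient group, so (3) follows from Proposition \ref{dad}. A virtually polycyclic group has a finite-index subgroup that is a cocompact lattice in a connected solvable Lie group \cite[Theorem 4.28]{Ra}. Conley, Jackson, Marks, Seward and Tucker-Drob \cite[\S10]{CJ} proved that all free Cantor actions of such a group have finite dynamic asymptotic dimension. So Proposition \ref{dad} also gives (2).
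\end{proof}

\section{Return equivalence and homeomorphism groups}\label{sec-return}

Two minimal matchbox manifolds are {\bf return equivalent} if some homeomorphism $\psi$ between nonempty open subsets of transversals conjugates the induced holonomy pseudogroups.

\begin{proof}[Proof of Theorem \ref{return}]
Theorem \ref{main} shows that (2) implies (3). That (3) implies (1) is \cite[Theorem 1.1]{CHL}. It remains to show that (1) implies (2). This is an instance of Haefliger's principle that such spaces classify their holonomy groupoids \cite{Hae}, and we give the argument.

By minimality, $\psi$ induces a bijection between the leaves of $M$ and those of $\Om$. Let $E$ be the set of pairs $(m,y)$ that lie in corresponding leaves. Consider tubes $\chi$ in $M$ through an open subset $\Sigma$ of the domain of $\psi$, and tubes $\alpha$ in $\Om$ through $\psi(\Sigma)$. They give charts
$$(s,p,q)\longmapsto\bigl(\chi(s,p),\alpha(\psi(s),q)\bigr)$$
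on $E$. These charts are compatible, because the holonomy germ between two points of a leaf is unique and $\psi$ conjugates such germs. Both projections of $E$ are surjective submersions with contractible fibers. By Lemma \ref{lift} they have sections, which define maps $f:M\to\Om$ and $g:\Om\to M$.

Given $m_0$, choose a chart in which $\chi$ contains both $m_0$ and $gf(m_0)$ in one plaque, and $\alpha$ contains $f(m_0)$ in the corresponding plaque. In this chart, the map $m\mapsto(m,gf(m))$ is seen to be a continuous section of the groupoid of $M$. By Lemma \ref{lift} it is homotopic through sections to the diagonal. Hence $gf\simeq\id$, and likewise $fg\simeq\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homeo}]
Let $\Delta$ be the $k$-disk, with $k\ge1$, and foliate $\Om\times\Delta$ by the sets $\ell\times\{t\}$. We first check that this space has finite tube dimension. Let $r$ and $\cW$ be given. Since $\Delta$ is compact, each compact subset of a leaf of $\Om$ has an open neighborhood $W$ such that $W\times V$ lies in a member of $\cW$ for every sufficiently small $V\subset\Delta$. Apply Definition \ref{tubedim} to these sets $W$. Then multiply the finitely many pieces by the members of a fine closed cover of $\Delta$ with $k+1$ colors, disjoint within each color.

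Now let $h_t$, for $t\in\partial\Delta$, be a continuous family of homeomorphisms of $\Om$. When $k=1$, assume that its two members are homotopic. Fix one member $h_*$. The leafwise distance from $h_*(x)$ to $h_t(x)$ is bounded, by compactness, so $(x,t)\mapsto(h_*(x),h_t(x))$ is continuous into $\cG$.

By Lemma \ref{lift}, the family extends to maps $f_t$ for $t\in\Delta$, with $(h_*(x),f_t(x))$ continuous into $\cG$. We may take $f_t$ to be radially constant near $\partial\Delta$. By the same lemma, $(x,t)\mapsto(f_t(x),t)$ is leafwise homotopic to $h_*\times\id$, so it is a leafwise homotopy equivalence. Theorem \ref{relative}, with $A=\Om\times\partial\Delta$, replaces it by a homeomorphism that preserves $t$ and is unchanged on $A$. Thus the family $h_t$ extends over $\Delta$ within $\Homeo(\Om)$.

For $k=1$ this says that homotopic homeomorphisms are isotopic. For $k\ge2$ it says that $\pi_{k-1}$ vanishes at every base point. Every self-equivalence is homotopic to a homeomorphism by Theorem \ref{main}.
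\end{proof}

We end with the role of each hypothesis, and with what is not proved here.

\begin{enumerate}
\item Some condition on the topology of the leaves is needed in Theorem \ref{return}. There are return equivalent Cantor bundles over surfaces that are not homeomorphic \cite{CHL}.

\item Finite tube dimension takes the place of the small cocycles in \cite{CS}. Small cocycles produce a single grid of large cubes, and such a grid need not exist. We use instead a bounded number of families of large pieces, which always exist in a tiling space. The hypothesis is a strong form of amenability. We prove nothing about measure-preserving Cantor bundles over hyperbolic manifolds, or about tiling spaces of infinite covering dimension.

\item The Lie group enters the proof of Theorem \ref{relative} only through Corollary \ref{bounded}. The same proof applies to any uniformly contractible complete Riemannian manifold for which that corollary holds. We do not know whether this includes every such manifold of bounded geometry and finite asymptotic dimension.
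\end{enumerate}

\end{document}
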